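\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Ui}{\mathrm{U}_q^{\mathrm{int}}}
\newcommand{\lo}{\mathfrak{l}}
\newcommand{\uo}{\mathfrak{r}}
\newcommand{\ot}{\otimes}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\Ind}{Ind}
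\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Singular localization for quantum groups at arbitrary $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the derived global sections of quantum differential operators on a parabolic flag manifold for every $q\in\C^*$. For every $q$ and every central character we then decide whether global sections give a derived equivalence, and whether they give an abelian one. The computation proves a conjecture of Tanisaki on localization at roots of unity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Beilinson and Bernstein identified the modules over a semisimple Lie algebra having a regular central character with twisted $\D$-modules on the flag manifold. The identification is abelian for a dominant twist, \cite{BB81}, and derived in general, \cite{BB83}. Bezrukavnikov, Mirkovi\'c and Rumynin proved the derived statement in characteristic $p$, \cite{BMR08}, and treated singular characters by passing to $G/P$, \cite{BMR06}.

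For a quantum group $\U_q$ at generic $q$, that is, $q$ not a root of unity, regular localization is due to Tanisaki, \cite{T05}, and to Backelin and Kremnizer, \cite{BK06}. The main theorem of \cite{BK13} is the singular version: if $q$ is generic and the twist is dominant and $P$-regular, then global sections on the quantized $G/P$ are an equivalence.

\subsection{}
Here we drop the assumption on $q$ and find the exact conditions on the twist. A twist is a point $t$ of the maximal torus $T$, normalized so that the Weyl group acts without a shift. We write $\Mod(\D_P^t)$ for the category of $t$-twisted quantum $\D$-modules on $G/P$ and $\A$ for the algebra of invariant quantum differential operators on $G$. Its central reduction at $t$ is $\A^t$. They are defined in Section \ref{s:D} in terms of quantized function algebras, so as to make sense for all $q$.

For generic $q$ these are the category and the algebras $\Ui$, $\U_q^\lambda$ of \cite{BK13}, with $t=q^{-2(\lambda+\rho)}$. At a root of unity $\A$ is a reflection equation algebra. Small orders apart, this is the ad-integrable part of the even De Concini--Kac form, \cite{LTV}. See Section \ref{s:app}.

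\begin{theorem}\label{main}
Let $q\in\C^*$ and $t\in T$. Let $P$ be a parabolic subgroup and $\Phi_P$ the root system of its Levi factor.
\begin{enumerate}
\item[i)] $R\Gamma(\D_P^t)=\A^t$.
\item[ii)] $R\Gamma:D^b(\Mod(\D_P^t))\to D^b(\Mod(\A^t))$ is an equivalence if and only if
\[\beta(t)\neq1\quad\text{for all }\beta\in\Phi^+\setminus\Phi_P.\]
\item[iii)] $\Gamma:\Mod(\D_P^t)\to\Mod(\A^t)$ is an equivalence if and only if
\[\beta(t)\notin\{1,q_\beta^2,q_\beta^4,\dots\}\quad\text{for all }\beta\in\Phi^+\setminus\Phi_P.\]
\end{enumerate}
\end{theorem}

The main theorem of \cite{BK13} is the ``if'' half of iii) for generic $q$. The equivalences also hold in families, see Theorem \ref{suff}.

\subsection{}
At roots of unity the theorem is new already for $P=B$. Regular derived localization was stated in \cite{BK08}, and i) is stated in \cite{BK13}, for all but small roots of unity, by reduction to \cite{BK08,BK11}. However, Tanisaki reports a gap in the published proof at roots of unity, \cite[1.5]{T3}, and we use none of these results. In \cite{T2} he posed regular derived localization as a conjecture and reduced it to a formula for the induction of the function algebra of $B$. He proved the formula in type $A$, \cite{T4}. He proved the conjecture when the order $\ell$ of $q$ is a prime power and $t^\ell$ has finite order prime to $\ell$, \cite{T3}. As far as we know these are the best results to date, compare \cite{T5} and \cite[0.2]{Vu}. Our Theorem \ref{ind} is the formula in full. By the reduction in \cite{T2} it gives:

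\begin{cor}\label{tan}
Let $G$ be simple and simply connected. Let $\ell$ be odd, larger than the Coxeter number, prime to the order of the center of $G$, and prime to $3$ in the exceptional types. Let $\U_\zeta$ be the De Concini--Kac algebra at $\zeta=e^{2\pi i/\ell}$. Then, in the notation of \cite{T2}, for every regular $t$ there is an equivalence
\[R\Gamma:D^b(\Mod_{coh}(Fr_*\D_{\mathcal B_\zeta,t}))\longrightarrow D^b(\Mod_f(\U_\zeta\ot_{Z_{Har}(\U_\zeta)}\C_t)).\]
\end{cor}

A singular version is also asked for in \cite{T2}, where it is observed that the centralizer of $t$ need not be a Levi subgroup. By ii), the parabolics that work are precisely those whose Levi factor contains this centralizer.

\subsection{}
The proof of i) rests on the theory of $B$-modules of Polo, van der Kallen and Mathieu, \cite{Po,vdK,Mat}. Canonical bases were applied to that theory in \cite{W,RH,Jo06}. We prove the quantum statements that we need, but claim no originality for them. Steinberg's weights were combined with the same theory in \cite{SvdK}.

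For ii) and iii) we use neither the Frobenius center nor Azumaya algebras. We look at a shortest weight that detects a given complex, somewhat as with minimal $K$-types, and move it to the dominant chamber one simple reflection at a time. The reflections are versions of the intertwining functors of \cite{BB83,BMR06}.

\section{Preliminaries on quantum groups}

\subsection{Root data}
Let $G\supseteq B\supseteq T$ be a complex connected reductive group with simply connected derived group, a Borel subgroup and a maximal torus. Levi subgroups of $G$ are of the same kind, so all we prove applies to them. Let $\Lambda$ be the character lattice, $\Phi^+$ the roots of $B$, $\Pi$ the simple roots, $\rho$ half the sum of $\Phi^+$ and $\W$ the Weyl group, with longest element $w_0$. Choose fundamental weights $\omega_\alpha\in\Lambda$, $\alpha\in\Pi$. Fix a positive definite $\W$-invariant rational form on $\Lambda$ with $(\beta,\beta)\in2\mathbb Z$ for all roots, and put $|\mu|^2=(\mu,\mu)$. Rational powers of $q$ are defined by a fixed logarithm, and $q_\beta=q^{(\beta,\beta)/2}$.

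Parabolic subgroups $P$ contain $B$. The Levi factor $L$ has simple roots $\Pi_P$, roots $\Phi_P$ and Weyl group $\W_P$. A \emph{$P$-character} is a weight orthogonal to $\Pi_P$. Let $\Z_B=\C[T]$, with basis $x^\gamma$, $\gamma\in\Lambda$, and put $\Z_P=\Z_B^{\W_P}$. This is a polynomial ring with some variables inverted, and $\Z_B$ is free over it, \cite{St}.

\subsection{Modules and induction}\label{s:facts}
From now on all groups are quantized, and we omit $q$ from their names. Thus $\Rep P$ consists of the integrable modules of type 1 over Lusztig's divided power form of $\U_q(\mathfrak p)$, and $\rep P$ of the finite dimensional ones. The coproduct is
\[E_\alpha\mapsto E_\alpha\ot1+K_\alpha\ot E_\alpha,\qquad F_\alpha\mapsto F_\alpha\ot K_{-\alpha}+1\ot F_\alpha.\]
Left and right duals are identified by $K_{2\rho}$, and $1_\mu$ is the projector onto the weight $\mu$. The matrix coefficients $c_{f,e}$ of $P$-modules form a Hopf algebra $\OO(P)$, a quotient of $\OO(G)$, whose right comodules are the $P$-modules. We use Sweedler's notation. The coefficient of the one-dimensional module $\C_\gamma$ is $e^\gamma$. The Weyl and dual Weyl modules of $G$ are $\Delta(\lambda)$ and $\nabla(\lambda)$.

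The following facts are standard for all $q$, see \cite{APW,A,RH} and, for (d), \cite[29.3]{Lu} or \cite[\S3]{T3}.

(a) Derived induction between parabolics is transitive, satisfies the tensor identity and Kempf vanishing, and has finite cohomological dimension. The functors $R^i\Ind$ commute with direct limits and preserve finite dimensionality. The Euler characteristic of $R\Ind_B^G\C_\mu$ does not depend on $q$.

(b) Let $P\subseteq Q$ and let $L$ be the Levi factor of $Q$. Multiplication, in either order, gives $\OO(P)\cong\N\ot\OO(P\cap L)$, where $\N$ is the space of left $L$-invariant functions on $Q$. After restriction to $L$ we have $R\Ind_P^Q=R\Ind_{P\cap L}^L$.

(c) For a simple reflection $s=s_\alpha$ let $P_s$ be the minimal parabolic, $L_s$ its Levi factor, and $\Delta_s$, $\nabla_s$ the (dual) Weyl modules of $L_s$. For $E\in\rep B$ put $\DD_sE=(R\Ind_B^{P_s}E^*)^*$. Then $R\Hom_B(E,Y)=R\Hom_{P_s}(\DD_sE,Y)$ for complexes $Y$ of $P_s$-modules. Moreover $\DD_s\C_\nu$ is $\Delta_s(\nu)$, $0$ or $\nabla_s(s\nu-\alpha)[1]$, according as $\pr\nu\alpha$ is $\ge0$, $=-1$ or $\le-2$.

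(d) Let $\OO(P)_{ad}$ be $\OO(P)$ with the action $(uh)(y)=h(S(u_2)yu_1)$. For a finite saturated set $\pi$ of dominant weights let $\OO_\pi(G)$ be spanned by the coefficients of the modules whose dominant weights lie in $\pi$. If $\lambda$ is maximal in $\pi$, then $\OO_\pi(G)/\OO_{\pi\setminus\lambda}(G)\cong\nabla(\lambda)\ot\Delta(\lambda)^*$, compatibly with right and left translations and hence with the adjoint action.

\smallskip
Let $\OO$ denote $\OO(G)$ with the action $(uh)(y)=h(yu)$. It is an algebra in $\Rep G$. By the theorem on Hopf modules every $\OO$-module in $\Rep G$ is a sum of copies of $\OO$, and so is an injective $G$-module. Hence, as vector spaces,
\begin{equation}\label{e:ind}
H^i(P,\OO\ot X)\cong R^i\Ind_P^GX,\qquad X\in\Rep P.
\end{equation}

\begin{lemma}[compare {\cite[Proposition 3.3]{BK13}}]\label{ample}
Every $E\in\rep P$ is a quotient of a sum of modules $V\ot\C_\gamma$, with $V\in\rep G$ and $\gamma$ a dominant $P$-character.
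\end{lemma}
\begin{proof}
For very dominant $\lambda'$, the module $\Delta(\lambda')$ is free over the positive part of the quantum group, on its lowest weight vector, in a large range of weights. So any weight vector of $E$ is in the image of a $B$-map $\Delta(\lambda')\ot\C_\lambda\to E$ with $\lambda$ dominant. This extends to a $P$-map from $\Delta(\lambda')\ot\Delta_L(\lambda)$. For large $\gamma$ the lowest weight of $\Delta_L(\lambda)\ot\C_{-\gamma}$ is antidominant, and this module is then a quotient of a Weyl module of $G$.
\end{proof}

\subsection{Braidings}
Let $\Theta=\sum\Theta^-\ot\Theta^+$ be the quasi-$R$-matrix and put
\[c_{E,V}:E\ot V\to V\ot E,\qquad e\ot v\mapsto q^{-(\wt e,\wt v)}\Theta(v\ot e),\]
as in \cite[Ch.~7]{Ja}. This is an isomorphism of $P$-modules, satisfying the hexagon identities, in two cases. The first is $E\in\Rep P$, $V\in\Rep G$. The second is that $V\in\Rep P$ and $E$ is an $L$-module inflated to $P$. There $c_{E,V}$ is the braiding of $L$. It intertwines the divided powers of $E_\alpha$, $\alpha\notin\Pi_P$, because these kill $E$ and commute with the $F$'s of $L$, while the scalar factor accounts for the $K_\alpha$ in the coproduct. For $P=B$ this two-sided structure is used in \cite{JLSS}.

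\section{Modules over quantum differential operators}\label{s:D}

\subsection{The categories $\CC_P$}
We first quantize sheaves on $P$ that are equivariant for conjugation. The result is a category of anti-Yetter--Drinfeld modules, \cite{HKRS}.

\begin{definition}
An object of $\CC_P$ is a $P$-module $X$ with a left action of the algebra $\OO(P)$ such that, for each $E\in\rep P$, the following is a $P$-map:
\[a_E:E\ot X\ot E^*\to X,\qquad e\ot m\ot f\mapsto c_{f,e}\,m.\]
Equivalently, the coaction sends $hm$ to $h_2m_0\ot h_3m_1S(h_1)$.
\end{definition}

This is a Grothendieck category. The forgetful functor to $\Rep P$ has the exact left adjoint $M_P(E)=\OO(P)\ot E$, with coaction $h\ot e\mapsto h_2\ot e_0\ot h_3e_1S(h_1)$. We call these objects \emph{free}. The object $M_P(\C)=\OO(P)_{ad}$ plays the part of the universal Verma module.

For $V\in\Rep G$ and $X\in\CC_P$ the maps $(1\ot a_E)(c_{E,V}\ot1\ot1)$ make $V\ot X$ an object of $\CC_P$. So $\Rep G$ acts on $\CC_P$, and $M_P(V\ot E)\cong V\ot M_P(E)$ by adjunction.

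For $X$ in the unbounded derived category $D(\CC_P)$ and $E\in\rep P$ we consider the graded space
\[h_X(E)=\Ext_P^\bullet(E,X)=\Ext^\bullet_{\CC_P}(M_P(E),X).\]
If it vanishes for all $E$ then $X=0$. Indeed, any cocycle lies in a finite dimensional submodule of cocycles.

\subsection{Central operators}
The formula $\theta(m)=m_1m_0$ defines an endomorphism of the identity functor of $\CC_P$. For $\theta(hm)=h_3m_1S(h_1)h_2m_0=h\theta(m)$, and the coaction sends $\theta(m)$ to $m_3m_0\ot m_4m_1S(m_2)=\theta(m_0)\ot m_1$.

For $W\in\rep L$ let $z_W$ be the $P$-map
\[X\xrightarrow{1\ot\mathrm{coev}}X\ot W\ot W^*\xrightarrow{c_{W,X}^{-1}\ot1}W\ot X\ot W^*\xrightarrow{a_W}X.\]
It commutes with each $a_E$, by the hexagon identity and because $c_{W,E}$ identifies the coefficients of $W\ot E$ and $E\ot W$. The hexagon identities also give $z_{W\ot W'}=z_Wz_{W'}$, and show that $z_W$ acts on $V\ot X$ as $1\ot z_W$. If $c^{-1}_{W,X}(m\ot w)=\sum r'w\ot r''m$, then
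\begin{equation}\label{e:z}
z_W(m)=\sum\operatorname{tr}_W(\,\cdot\,r')\,(r''m),
\end{equation}
so $z_W$ depends only on the character of $W$. Thus $\CC_P$ is a $\Z_P$-linear category. For $P=B$ we get $x^\gamma(m)=q^{(\gamma,\wt m)}e^\gamma m$. Evaluating on the generator of $M_B(\C_\mu)$ we find
\begin{equation}\label{e:theta}
\theta=q^{-(\mu,\mu)}x^\mu\quad\text{on }M_B(\C_\mu),\text{ and hence on }h_X(\C_\mu).
\end{equation}

\subsection{Direct and inverse image}
For $P\subseteq Q$ there is an adjoint pair $\pi^*:\CC_Q\rightleftarrows\CC_P:\pi_*$. Here $\pi^*Y=\OO(P)\ot_{\OO(Q)}Y$ and $\pi_*X=\Ind_P^QX$. The maps $a_E$ for $\pi_*X$ come from those for $X$ by Frobenius reciprocity. Both functors commute with the action of $\Rep G$, and $\pi^*M_Q(E)=M_P(E)$.

An $\OO(Q)$-linear $P$-map from $Y\in\CC_Q$ to $X\in\CC_P$ commutes with $\theta$. It also commutes with $\Z_Q$, since the functions in \eqref{e:z} vanish on $P$ unless the weight of $r'$ is in the span of $\Pi_P$. Hence $\pi^*$, $\pi_*$ and their adjunction respect $\theta$ and $\Z_Q$.

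The forgetful functors preserve K-injective complexes, so $R\pi_*$ is $R\Ind_P^Q$ on underlying modules and $h_{R\pi_*X}(E)=h_X(E)$ for $E\in\rep Q$. Its left adjoint $L\pi^*$ is computed by the bar resolution, which consists of free objects. Both are transitive. If $L$ is the Levi factor of $Q$, restricting the group to $P\cap L$ and the algebra to $\OO(P\cap L)\subseteq\OO(P)$ gives a $\Z_P$-linear functor $\CC_P\to\CC_{P\cap L}$. It commutes with $R\pi_*$ by \ref{s:facts}(b).

\begin{lemma}\label{koszul}
Let $s=s_\alpha$ be simple and $Y\in D(\CC_{P_s})$. For each $\nu\in\Lambda$ there is a long exact sequence
\[\cdots\to h_Y(\DD_s\C_{\nu-\alpha})\to h_Y(\DD_s\C_\nu)\to h_{L\pi^*Y}(\C_\nu)\to\cdots,\]
whose second map is induced by the natural $B$-map $Y\to L\pi^*Y$.
\end{lemma}
\begin{proof}
Put $\omega=\omega_\alpha$. Let $v$ and $f$ be highest weight vectors of the two-dimensional module $\Delta_s(\omega)$ and of its dual. The group $L_s$ is the product of a torus and quantum $SL_2$ or $GL_2$, and $c=c_{f,v}$ is the lower left matrix entry. By \ref{s:facts}(b), left multiplication by $c$ on $\OO(P_s)$ is injective with cokernel $\OO(B)$. We may assume that $Y$ is a bar resolution. Multiplication by $c$ is a restriction of $a_{\Delta_s(\omega)}$, so we get an exact sequence of complexes of $B$-modules
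\[0\to\C_\omega\ot Y\ot\C_{-s\omega}\to Y\to\pi^*Y\to0.\]
Apply $\Ext_B^\bullet(\C_\nu,-)$ and use $\omega-s\omega=\alpha$.
\end{proof}

\subsection{Definition of quantum $\D$-modules}
\begin{definition}\label{def}
Let $\Mod(\widetilde\D_P)$ be the category of objects $\M\in\CC_P$ with an associative unital action $\OO\ot\M\to\M$ in $\CC_P$. For a commutative $\Z_P$-algebra $\Sigma$, let $\Mod(\D_P^\Sigma)$ consist of such objects with an action of $\Sigma$ extending that of $\Z_P$. Put $\Gamma(\M)=\M^P$.
\end{definition}

The functor $\Gamma$ is represented by $\widetilde\D_P=\OO\ot M_P(\C)$ and by $\D_P^\Sigma=\widetilde\D_P\ot_{\Z_P}\Sigma$, respectively. Put
\[\A=\End(\widetilde\D_G)^{op},\qquad\A^\Sigma=\A\ot_{\Z_G}\Sigma.\]
Then $\pi^*$ gives an algebra map $\A^\Sigma\to\End(\D_P^\Sigma)^{op}=\Gamma(\D_P^\Sigma)$, so $\Gamma$ takes values in $\A^\Sigma$-modules. When $\Sigma=\C_t$ is given by evaluation at $t\in T$ we write $\D_P^t$ and $\A^t$.

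\section{Global sections}

On $M_B(\C)=\OO(B)_{ad}$ the operator $x^\gamma$ is right multiplication by $e^\gamma$. On $\OO(G)_{ad}$ the ring $\Z_G$ acts by right multiplication by characters. This section is devoted to

\begin{theorem}\label{ind}
For every $q\in\C^*$ we have $R^{>0}\Ind_B^G\OO(B)_{ad}=0$, and restriction of functions induces an isomorphism
\[\Psi:\OO(G)_{ad}\ot_{\Z_G}\Z_B\longrightarrow\Ind_B^G\OO(B)_{ad}.\]
\end{theorem}

\subsection{Demazure modules}
Let $\lambda$ be dominant and $\mu\in\W\lambda$, and let $v_\mu\in\Delta(\lambda)$ be the extremal vector. We quote four results on canonical bases.

(C1) When $q$ is an indeterminate, the $B$-module generated by $v_\mu$ is spanned by a subset $\bB(\mu)$ of the canonical basis, the \emph{Demazure crystal}. For $\alpha\in\Pi$, each $\alpha$-string meets $\bB(\mu)$ in the empty set, in its top element, or in the whole string. If $\pr\mu\alpha\ge0$, then $\bB(s_\alpha\mu)$ is the union of the strings that meet $\bB(\mu)$. See \cite{K}.

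(C2) An intersection of Demazure crystals of $\Delta(\lambda)$ is a union of Demazure crystals. Indeed, in the path model $\bB(w\lambda)$ consists of the paths with initial direction at most $w$ in the Bruhat order, \cite{Li}.

(C3) For dominant $\nu$, the subset $\bB(w_0\lambda)\ot v_\nu$ of the crystal of $\Delta(\lambda)\ot\Delta(\nu)$ meets each connected component in a Demazure crystal. See \cite{LLM} and \cite[Theorem 2.11]{Jo03}. (Our coproduct reverses Kashiwara's order of the factors.)

(C4) A finite dimensional based module has a filtration by submodules spanned by parts of the basis, whose quotients are Weyl modules with their canonical bases, one for each component of the crystal. A tensor product of based modules is based, with basis $b\diamond b'$. Both statements hold for the integral forms. See \cite[27.1, 27.3]{Lu}.

\smallskip
Now let $q$ be arbitrary and let $V(\mu)\subseteq\Delta(\lambda)$ be the span of $\bB(\mu)$. This \emph{Demazure module} is a $B$-submodule with lowest weight $\mu$. It is a $P_{s_\alpha}$-submodule if $\pr\mu\alpha\le0$.

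\begin{lemma}\label{flag}
i) For $s=s_\alpha$ simple, $\DD_sV(\mu)$ is $V(s\mu)$ if $\pr\mu\alpha>0$, and $V(\mu)$ otherwise.

ii) For all dominant $\lambda$ and all $\mu\in\Lambda$, the module $\Delta(\lambda)\ot V(\mu)$ has a filtration by Demazure modules.
\end{lemma}
\begin{proof}
i) The functor $\DD_s$ fixes $P_s$-modules, which settles the second case. In the first, (C1) and (C4) for $L_s$ give a $(B\cap L_s)$-filtration of $V(s\mu)/V(\mu)$ with quotients $\Delta_s(\nu)/\C_\nu$. By \ref{s:facts}(b),(c), $\DD_s$ kills this module.

ii) Suppose that $\mu$ is dominant, so $V(\mu)=\C v_\mu$. The quasi-$R$-matrix fixes $b\ot v_\mu$, hence $b\diamond v_\mu=b\ot v_\mu$. So $\Delta(\lambda)\ot v_\mu$ is spanned by a part of the basis of $\Delta(\lambda)\ot\Delta(\mu)$. Intersect it with the filtration (C4). By (C3) the quotients are Demazure modules. The general case follows from i) and $\DD_s(\Delta(\lambda)\ot E)=\Delta(\lambda)\ot\DD_sE$.
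\end{proof}

\subsection{A filtration of $\OO(B)$}
Fix an injective additive map $\hgt:\Lambda\to\mathbb R$ which is positive on $\Phi^+$. Write $\nu\prec\mu$ if $|\nu|<|\mu|$, or if $|\nu|=|\mu|$ and $\hgt\nu>\hgt\mu$. This is a total order with finite initial segments, and the weights of $V(\mu)$ are $\preceq\mu$. Let $\OO_{\preceq\mu}(B)$ be spanned by the coefficients of the $B$-modules with all weights $\preceq\mu$, and define $\OO_{\prec\mu}(B)$ likewise.

Let $\partial V(\mu)$ be the sum of the $V(\kappa)\subsetneq V(\mu)$, $\kappa\in\W\mu$, and put $N(\mu)=(V(-\mu)/\partial V(-\mu))^*$. The characters of $V(\mu)$ and $N(\mu)$ do not depend on $q$.

\begin{lemma}\label{hw}
i) If $|\nu|\le|\mu|$, then $\Ext^i_B(V(\mu),\C_\nu)$ is $\C$ for $i=0$, $\nu=\mu$, and is zero otherwise.

ii) For all $\mu,\nu$, the space $\Ext_B^i(V(\nu),N(\mu))$ is $\C$ for $i=0$, $\nu=\mu$, and is zero otherwise.

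iii) For the adjoint action, $\OO_{\preceq\mu}(B)/\OO_{\prec\mu}(B)\cong N(\mu)\ot V(\mu)^*$.
\end{lemma}
\begin{proof}
i) If $\Ext^i_B(\C_\mu,\C_\nu)\ne0$, then $\nu-\mu$ is a sum of at least $i$ positive roots. For dominant $\mu$ a nonempty sum forces $|\nu|>|\mu|$, which proves the claim. Otherwise choose $s=s_\alpha$ with $\pr\mu\alpha<0$. By Lemma \ref{flag},
\[R\Hom_B(V(\mu),\C_\nu)=R\Hom_{P_s}(V(\mu),R\Ind_B^{P_s}\C_\nu)=R\Hom_B(V(s\mu),R\Ind_B^{P_s}\C_\nu).\]
The weights of $R\Ind_B^{P_s}\C_\nu$ lie on the segment from $\nu$ to $s\nu$. The endpoints occur only if $\pr\nu\alpha\le0$, and then once, in degree $0$. So $s\mu$ occurs exactly when $\nu=\mu$. We conclude by descending induction on $\hgt\mu$ within the orbit.

ii) By i), $V(\mu)$ has simple head, so it is generated by $v_\mu$. Hence $N(\mu)$ has socle $\C_\mu$, and its other weights are shorter than $\mu$. The case $\nu\succeq\mu$ now follows from i).

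It remains to see that $\Ext_B^\bullet(\C_\nu,N(\mu))=0$ for $\nu\prec\mu$. Dually, we need $\Ext_B^\bullet(-,\C_{-\nu})$ to kill $V(-\mu)$ and $\partial V(-\mu)$. By i) it kills each Demazure module $V(\kappa)\subseteq V(-\mu)$, since $|\kappa|=|\mu|$ and $\hgt\kappa\ge\hgt(-\mu)$ exclude $\kappa=-\nu$. It kills sums of these by (C2), the Mayer--Vietoris sequence and induction on the dimension.

iii) The $B$-modules with weights $\preceq\mu$ are the modules over the finite dimensional algebra $H=\OO_{\preceq\mu}(B)^*$. We have shown that $V(\nu)$ and $N(\nu)$ are the projective cover and the injective hull of $\C_\nu$ among modules with weights $\preceq\nu$. So they are the standard and costandard $H$-modules. Since $\Ext^2_H$ embeds in $\Ext^2_B$, it vanishes from standard to costandard modules. Hence $H$ is quasi-hereditary, \cite[Theorem 1]{DR}. In particular $H1_\mu H\cong H1_\mu\ot1_\mu H$ as a bimodule, where $H1_\mu=V(\mu)$ and $(1_\mu H)^*=N(\mu)$. The quotient in iii) is the dual of $H1_\mu H$.
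\end{proof}

For $w\in\W$ put $J(w)=\{\alpha\in\Pi;\ w\alpha>0\}$, $\omega_{J(w)}=\sum_{\alpha\in J(w)}\omega_\alpha$ and $\varepsilon_w=w\omega_{J(w)}$. The next lemma is a form of Steinberg's theorem, \cite{St}.

\begin{lemma}\label{stein}
Each $\mu\in\Lambda$ is uniquely $w\lambda+\varepsilon_w$ with $w\in\W$ and $\lambda$ dominant, and $\mu$ is the $\prec$-largest weight of $\Delta(\lambda)\ot\C_{\varepsilon_w}$. The $x^{\varepsilon_w}$ form a basis of $\Z_B$ over $\Z_G$.
\end{lemma}
\begin{proof}
The equation $\mu=w(\lambda+\omega_{J(w)})$ says that $w$ is the longest element with $w^{-1}\mu$ dominant. For a weight $\kappa$ of $\Delta(\lambda)$ we have $|\kappa+\omega_{J(w)}|\le|\lambda+\omega_{J(w)}|$. Equality forces $\lambda-\kappa$ to be a sum of simple roots outside $J(w)$, and then $\hgt(w\kappa+\varepsilon_w)\ge\hgt\mu$. The last claim follows by unitriangularity.
\end{proof}

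\subsection{Proof of Theorem \ref{ind}}
\emph{Step a) Vanishing.} Put $Y_\mu=N(\mu)\ot V(\mu)^*$. By Lemmas \ref{flag} ii) and \ref{hw} ii),
\[H^i(B,\Delta(\lambda)^*\ot Y_\mu)=\Ext^i_B(\Delta(\lambda)\ot V(\mu),N(\mu))=0,\qquad i>0.\]
Since $\OO$ is filtered by dual Weyl modules, \eqref{e:ind} gives $R^{>0}\Ind_B^GY_\mu=0$. By Lemma \ref{hw} iii) this proves the vanishing in the theorem. It also shows that the $\Ind_B^G\OO_{\preceq\mu}(B)$ form an exhaustive filtration of the target of $\Psi$, with quotients $\Ind_B^GY_\mu$.

The source of $\Psi$ is $\bigoplus_w\OO(G)\ot x^{\varepsilon_w}$. Filter it by the submodules $\bigoplus_w\OO_{\pi(w,\mu)}(G)\ot x^{\varepsilon_w}$, where $\pi(w,\mu)$ is the set of dominant $\lambda$ with $w\lambda+\varepsilon_w\preceq\mu$. By Lemma \ref{stein} these sets are saturated and $\Psi$ respects the filtrations. So it suffices to prove that the graded pieces
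\[\psi_\mu:\nabla(\lambda)\ot\Delta(\lambda)^*\to\Ind_B^GY_\mu,\qquad\mu=w\lambda+\varepsilon_w,\]
are bijective.

\smallskip
\emph{Step b) Injectivity.} Compose $\psi_\mu$ with $\Ind_B^GY_\mu\to Y_\mu$ and with evaluation at $1_\mu$. The result is the functional $h\mapsto h(1_{w\lambda})$. As an element of the dual module $\Delta(\lambda)\ot\Delta(-w_0\lambda)$ it is a nonzero multiple of $v_{w\lambda}\ot v_{-w\lambda}$. It kills the submodule $\ker\psi_\mu$, so it is enough to see that this vector generates.

The product of a highest and a lowest weight generator generates a tensor product, which settles $w=1$. The same fact for $L_s$ shows that the submodule generated by $v_\kappa\ot v_{-\kappa}$, $\kappa\in\W\lambda$, contains $v_{s\kappa}\ot v_{-s\kappa}$. This settles all $w$.

\smallskip
\emph{Step c) Dimensions.} We must show $\dim\Ind_B^GY_\mu\le(\dim\Delta(\lambda))^2$. By Step a) the left side is an Euler characteristic, so it does not depend on $q$. We may therefore work with the classical group.

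The module $Y_\mu^*=V(\mu)\ot V(-\mu)/\partial V(-\mu)$ is generated over $B$ by $y=v_\mu\ot v_{-\mu}$. Indeed, the positive root vectors $E_\beta$ with $(\beta,\mu)\ge0$ kill $v_\mu$ and the others kill $v_{-\mu}$. By the PBW theorem the former produce from $y$ the product of $v_\mu$ with the whole second factor, and this subspace generates.

Let $\alpha\in\Pi$ and $m=\pr\lambda\alpha$, and let $\beta$ be the positive one of $\pm w\alpha$. We claim that $E_\beta^{m+1}y=0$. If $\alpha\in J(w)$, then $\pr\mu\beta=m+1$, so $E_\beta v_\mu=0$ and $E_\beta^{m+1}v_{-\mu}$ is an extremal vector in $\partial V(-\mu)$. If $\alpha\notin J(w)$, then $\pr\mu\beta=-m$, so $E_\beta v_{-\mu}=0$ and $E_\beta^{m+1}v_\mu=0$.

The multiplicity of a simple $G$-module $V$ in $\Ind_B^GY_\mu$ is $\dim\Hom_B(Y_\mu^*,V^*)$. A vector of weight zero in $V^*$ is killed by $E_\beta^{m+1}$ if and only if it is killed by $E_{-\beta}^{m+1}$. Translating the image of $y$ by $w^{-1}$, we bound the multiplicity by
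\[\dim\{v\in(V^*)_0;\ E_\alpha^{\pr\lambda\alpha+1}v=0\text{ for all }\alpha\in\Pi\}.\]
By \cite[Theorem 2.1]{PRV} this number is the multiplicity of $V$ in $\Delta(\lambda)\ot\Delta(\lambda)^*$. \qed

\subsection{The parabolic case}
\begin{proposition}\label{proj}
Consider $\pi^*$ and $\pi_*$ for $B\subseteq P$. For $Y\in D(\CC_P)$ the unit of adjunction induces an isomorphism
\[Y\ot_{\Z_P}\Z_B\longrightarrow R\pi_*L\pi^*Y.\]
Moreover, the free objects of $\CC_P$ are flat over $\Z_P$.
\end{proposition}
\begin{proof}
By the bar resolution and finiteness of cohomological dimension we may take $Y=M_P(E)$. Multiplication as in \ref{s:facts}(b) gives
\[M_P(E)\cong\N\ot M_L(E)\cong\N\ot E\ot M_L(\C),\qquad M_B(E)\cong\N\ot E\ot M_{B\cap L}(\C).\]
These isomorphisms respect $L$ and $\Z_P$, respectively $B\cap L$ and $\Z_B$, and are compatible with restriction of functions. Now apply the tensor identity and Theorem \ref{ind} for $L$.

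Let $K^\bullet$ be a free resolution of finite length of a $\Z_B$-module $K$. As $M_B(E)$ is free over $\Z_B$, the complex $M_P(E)\ot_{\Z_P}K^\bullet$ computes $R\Ind_B^P(M_B(E)\ot_{\Z_B}K)$. This has no negative cohomology, so $\operatorname{Tor}_{>0}^{\Z_P}(M_P(E),K)=0$. Every $\Z_P$-module is a summand of such a $K$.
\end{proof}

\begin{cor}\label{sections}
For all $q$, $P$ and $\Sigma$ we have $R\Gamma(\D_P^\Sigma)=\A^\Sigma$. The object $\D_P^\Sigma$ is compact in the derived category of $\Mod(\D_P^\Sigma)$. For $\M$ in that category and $V\in\rep G$,
\begin{equation}\label{e:hV}
h_\M(V)\cong R^\bullet\Gamma(\M)^{\oplus\dim V}.
\end{equation}
\end{cor}
\begin{proof}
The forgetful functor to $\Rep P$ has the left adjoint $E\mapsto\OO\ot M_P(E)\ot_{\Z_P}\Sigma$, which is exact by flatness. Hence $R^i\Gamma=H^i(P,-)$. The adjoint sends $V$ to $\dim V$ copies of $\D_P^\Sigma$, because $\OO\ot V\cong\OO^{\oplus\dim V}$. This gives \eqref{e:hV}. For a module $\M$ the $R^i\Ind_P^G\M$ are $\OO$-modules in $\Rep G$, so $R^i\Gamma(\M)=(R^i\Ind_P^G\M)^G$. Thus $\Gamma$ has finite cohomological dimension and $R\Gamma$ commutes with direct sums, which is compactness.

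By Proposition \ref{proj}, the natural map $\OO(G)_{ad}\ot_{\Z_G}\Z_P\to R\Ind_P^GM_P(\C)$ becomes the isomorphism of Theorem \ref{ind} after the free extension $\Z_P\subseteq\Z_B$. So it is an isomorphism. Tensor it with a free resolution of $\Sigma$ of finite length, and use flatness and \eqref{e:ind}.
\end{proof}

This contains Theorem \ref{main} i).

\section{Singular localization}

For $j\ge0$ put $d_j=\prod_{\beta\in\Phi^+\setminus\Phi_P}(x^\beta-q_\beta^{2j})\in\Z_P$. The ``if'' parts of Theorem \ref{main} are the case $\Sigma=\C_t$ of

\begin{theorem}\label{suff}
Let $q\in\C^*$ and let $\Sigma$ be a commutative $\Z_P$-algebra.

i) If $d_0$ is invertible in $\Sigma$, then $R\Gamma:D(\Mod(\D_P^\Sigma))\to D(\Mod(\A^\Sigma))$ is an equivalence. It restricts to an equivalence of the bounded derived categories.

ii) If all $d_j$ are invertible in $\Sigma$, then $\Gamma:\Mod(\D_P^\Sigma)\to\Mod(\A^\Sigma)$ is an equivalence.
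\end{theorem}

For a generalized central character, take $\Sigma$ to be the local ring of $\Z_P$ at $t$ and restrict ii) to the objects on which its maximal ideal is locally nilpotent.

\subsection{Reflection in a simple root}
Fix $\alpha\in\Pi$ and put $s=s_\alpha$, $\omega=\omega_\alpha$. In this subsection $\pi^*$, $\pi_*$ and $\Ind$ refer to $B\subseteq P_s$.

Suppose given $X,X'\in D(\CC_B)$ and an isomorphism $\iota:R\pi_*X'\to R\pi_*X$. It identifies $h_{X'}$ with $h_X$ on $\rep P_s$. Let $\pr\mu\alpha=n\ge0$. Let $E$ be a finite dimensional $P_s$-module with weights among $\mu,\mu-\alpha,\dots,s\mu$, the extreme ones having multiplicity one. The maps $\C_\mu\to E\to\C_{s\mu}$ give
\[\tilde\varphi_\mu:R\Ind(X'\ot\C_{-s\mu})\to R\Ind(X'\ot E^*)\cong R\Ind(X\ot E^*)\to R\Ind(X\ot\C_{-\mu}).\]
Taking $P_s$-cohomology we get
\[\varphi_\mu:h_{X'}(\C_{s\mu})\to h_{X'}(E)\cong h_X(E)\to h_X(\C_\mu).\]
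Up to nonzero scalars these maps do not depend on $E$, since there is a map $\Delta_s(\mu)\to E$ which is bijective on both extreme weights. We shall give two criteria for $\varphi_\mu$ to be bijective. Call $\iota$ \emph{semilinear} if it intertwines $s(z)$ on $X'$ with $z$ on $X$, for all $z\in\Z_B$.

\begin{lemma}\label{eigen}
Let $\iota$ be semilinear. Suppose that $x^\alpha-q_\alpha^{2j}$ is invertible on $X$, and $x^{-\alpha}-q_\alpha^{2j}$ on $X'$, for $0\le j<n$. Then $\tilde\varphi_\mu$ and $\varphi_\mu$ are isomorphisms.
\end{lemma}
\begin{proof}
The claim for $\tilde\varphi_\mu$ can be checked after restriction to $L_s$, so assume $G=L_s$. It is then equivalent to the bijectivity of $\varphi_\mu$ for all $(V\ot X,V\ot X')$, $V\in\rep G$, and these satisfy the same hypotheses. So it suffices to treat $\varphi_\mu$. We use induction on $n$, the case $n=0$ being trivial.

Put $V=\Delta(\omega)$ and $\mu'=\mu-\omega$. The induction hypothesis for $(V^*\ot X,V^*\ot X')$ gives the middle isomorphism in the factorization
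\[\varphi_\mu:h_{X'}(\C_{s\mu})\to h_{X'}(V\ot\C_{s\mu'})\cong h_X(V\ot\C_{\mu'})\to h_X(\C_\mu).\]
All maps commute with $\theta$. They commute with $\Z_B$ if we twist its action on $X'$ by $s$. The weights of $V\ot\C_{\mu'}$ are $\mu$ and $\mu-\alpha$, and those of $V\ot\C_{s\mu'}$ are their reflections. By \eqref{e:theta}, on either side $\theta$ acts on the two corresponding spaces $h(\C_\nu)$ by
\[a=q^{-|\mu|^2}x^\mu\qquad\text{and}\qquad b=q^{-|\mu-\alpha|^2}x^{\mu-\alpha}=a\,q_\alpha^{2(n-1)}x^{-\alpha}.\]
Since $a-b$ is invertible, both long exact sequences split into the kernels of $\theta-a$ and $\theta-b$. The first map above is an isomorphism onto the kernel of $\theta-a$, and the last is an isomorphism on that kernel.
\end{proof}

\begin{definition}
Objects $X,X'\in D(\CC_B)$ form an \emph{$s$-pair} if we are given $Y\in D(\CC_{P_s})$ and an isomorphism $L\pi^*Y\cong X\oplus X'$, such that the adjoint maps $Y\to R\pi_*X$ and $Y\to R\pi_*X'$ are isomorphisms.
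\end{definition}

The notion is symmetric. An $s$-pair comes with an isomorphism $\iota$, and in particular $R\Ind_B^GX\cong R\Ind_B^GX'$.

\begin{lemma}\label{pairs}
i) If $X=L\pi^*Y_0$ for some $Y_0$, then $(X,X)$ is an $s$-pair.

ii) If $x^\alpha-1$ is invertible on $X$, there is an $s$-pair $(X,X')$ with $\iota$ semilinear and with the following property: if $z\in\Z_B$ is invertible, or zero, on $X$, then so is $s(z)$ on $X'$. If $X$ is bounded, so is $X'$.
\end{lemma}
We call the object $X'$ in ii) the \emph{$s$-partner} of $X$.
\begin{proof}
i) Take $Y=Y_0\oplus Y_0$ and the automorphism of $X\oplus X$ whose matrix has rows $(1,x^\omega)$ and $(1,1+x^\omega)$. Each row is a basis of $\Z_B$ over $\Z_{P_s}$, so Proposition \ref{proj} applies.

ii) Put $Y=R\pi_*X$. On $L\pi^*Y$ the ring $\Z_B$ acts in two ways: as on any object of $D(\CC_B)$, and through $X$. The actions commute and agree on $\Z_{P_s}$. After inverting $(x^\alpha-1)(x^{-\alpha}-1)$, the ring $\Z_B\ot_{\Z_{P_s}}\Z_B$ is a product of two factors, the diagonal and the graph of $s$. Accordingly $L\pi^*Y=X_+\oplus X'$, where the two actions agree on $X_+$ and differ by $s$ on $X'$. By Proposition \ref{proj},
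\[R\pi_*L\pi^*Y=Y\ot_{\Z_B}(\Z_B\ot_{\Z_{P_s}}\Z_B),\]
so $Y$ maps isomorphically to both $R\pi_*X_+$ and $R\pi_*X'$. The counit $L\pi^*Y\to X$ kills $X'$. Boundedness follows from the proof of Lemma \ref{koszul}.

It remains to show that the cone $C$ of $X_+\to X$ is zero. The triangle identity of the adjunction gives $R\pi_*C=0$. Lemma \ref{eigen} for $(C,0)$ and $\mu=\omega$ gives $R\Ind(C\ot\C_{-\omega})=0$. So $h_C$ kills $E$ and $E\ot\C_\omega$ for all $E\in\rep P_s$. By Lemma \ref{stein} for $L_s$ and induction along $\prec$ it kills every $\C_\nu$. Hence $C=0$.
\end{proof}

Say that $X\in D(\CC_B)$ is \emph{$r$-null} if $h_X(\C_\nu)=0$ whenever $|\nu|<r$.

\begin{lemma}\label{null}
Let $(X,X')$ be an $s$-pair with $X$ $r$-null. Then $X'$ is $r$-null, and $\varphi_\mu$ is bijective whenever $|\mu|=r$ and $\pr\mu\alpha\ge0$.
\end{lemma}
\begin{proof}
The functor $h_Y$ kills the $P_s$-modules whose weights have length less than $r$. By \ref{s:facts}(c), the weights of $\DD_s\C_\nu$ and of $\DD_s\C_{\nu-\alpha}$ lie on the segment from $\nu$ to $s\nu$. So $L\pi^*Y$ is $r$-null by Lemma \ref{koszul}, and so is its summand $X'$.

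For the second claim we may assume $\pr\mu\alpha>0$. Then all weights of $\DD_s\C_{\mu-\alpha}$ are shorter than $\mu$. By Lemma \ref{koszul} the two restriction maps give an isomorphism
\[h_Y(\Delta_s(\mu))\cong h_X(\C_\mu)\oplus h_{X'}(\C_\mu).\]
In particular $h_{X'}(\Delta_s(\mu))\to h_{X'}(\C_\mu)$ is onto. Its kernel is $h_{X'}(\C_{s\mu})$, because $h_{X'}$ kills the interior weights of $\Delta_s(\mu)$. This kernel maps isomorphically to $h_X(\C_\mu)$.
\end{proof}

\subsection{Chains of reflections}
A \emph{chain} is a sequence of weights $\mu_0,\dots,\mu_k$ with $\mu_0$ dominant and $\mu_i=s_i\mu_{i-1}$, where $s_i$ is the reflection in a simple root $\alpha_i$ with $(\mu_{i-1},\alpha_i)>0$.

\begin{lemma}\label{chain}
Given a chain, let $(X_{i-1},X_i)$ be $s_i$-pairs for $1\le i\le k$, such that each $\varphi_{\mu_{i-1}}:h_{X_i}(\C_{\mu_i})\to h_{X_{i-1}}(\C_{\mu_{i-1}})$ is bijective. Then the projection $V(\mu_k)\to\C_{\mu_k}$ induces an injection $h_{X_k}(\C_{\mu_k})\to h_{X_k}(V(\mu_k))$.
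\end{lemma}
\begin{proof}
For $k=0$ we have $V(\mu_0)=\C_{\mu_0}$. For $k>0$, let $E$ be the quotient of the $P_{s_k}$-module $V(\mu_k)$ by its weight spaces outside $\mu_k+\mathbb Z\alpha_k$. It may be used to define $\varphi_{\mu_{k-1}}$. The map $V(\mu_{k-1})\subseteq V(\mu_k)\to E$ factors through $\C_{\mu_{k-1}}$. Therefore the composition
\[h_{X_k}(\C_{\mu_k})\to h_{X_k}(V(\mu_k))\cong h_{X_{k-1}}(V(\mu_k))\to h_{X_{k-1}}(V(\mu_{k-1}))\]
is $\varphi_{\mu_{k-1}}$ followed by $h_{X_{k-1}}(\C_{\mu_{k-1}})\to h_{X_{k-1}}(V(\mu_{k-1}))$. By induction it is injective.
\end{proof}

\subsection{Proof of Theorem \ref{suff}}
Let $\M$ be a complex in $\Mod(\D_P^\Sigma)$. Regard it as an object of $D(\CC_P)$ and put $X=L\pi^*\M\in D(\CC_B)$. By Proposition \ref{proj},
\begin{equation}\label{e:XM}
h_X(E)=h_\M(E)\ot_{\Z_P}\Z_B,\qquad E\in\rep P.
\end{equation}
If $d_j$ is invertible in $\Sigma$, then each of its factors is invertible on $X$.

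\smallskip
\emph{Step a) If $d_0$ is invertible and $R\Gamma(\M)=0$, then $\M=0$.} By \eqref{e:hV} and \eqref{e:XM}, $h_X$ kills $\rep G$, and it suffices to show that it kills every $\C_\mu$. We use induction on $r=|\mu|$, so $X$ is $r$-null. We claim that
\begin{equation}\label{e:inj}
h_X(\C_\mu)\to h_X(V(\mu))\quad\text{is injective for all $\mu$ with }|\mu|=r.
\end{equation}

Build a chain ending in $\mu_k=\mu$ backwards. First use roots of $\Pi_P$, until an $L$-dominant weight $\mu_j$ is reached. Then continue with arbitrary simple roots. Put $X_k=\dots=X_j=X$. For $i>j$ the object $X$ is an inverse image from $P_{s_i}$, so $(X_{i-1},X_i)$ is an $s_i$-pair by Lemma \ref{pairs} i).

For $i\le j$ put $\beta_i=s_js_{j-1}\cdots s_{i+1}\alpha_i$. Each $s_l$ sends a positive root pairing negatively with $\mu_{l-1}$ to a positive root pairing negatively with $\mu_l$. So $\beta_i>0$ and $(\mu_j,\beta_i)<0$. As $\mu_j$ is $L$-dominant, $\beta_i\notin\Phi_P$, and $x^{\beta_i}-1$ is invertible on $X$. We can therefore define $X_{i-1}$, for $i=j,\dots,1$, as the $s_i$-partner of $X_i$: by Lemma \ref{pairs} ii), $x^{\alpha_i}-1$ is invertible on $X_i$ at each stage. Lemma \ref{null} shows that all $X_i$ are $r$-null and all $\varphi_{\mu_{i-1}}$ bijective. Lemma \ref{chain} gives \eqref{e:inj}.

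Now let $\lambda$ be dominant with $|\lambda|=r$. For a weight $\mu$ of $\Delta(\lambda)$ let $\Delta_{\ge\mu}$ and $\Delta_{>\mu}$ be the $B$-submodules spanned by the weight spaces of height at least $\hgt\mu$, respectively more than $\hgt\mu$. Suppose $h_X(\Delta_{\ge\mu})=0$, as is the case for the lowest weight. If $\mu\notin\W\lambda$, then $|\mu|<r$ and $h_X(\C_\mu)=0$. If $\mu\in\W\lambda$, the injection \eqref{e:inj} factors through $h_X(\Delta_{\ge\mu})$, so again $h_X(\C_\mu)=0$. In both cases $h_X(\Delta_{>\mu})=0$, and we pass to the next weight. Thus $h_X(\C_\mu)=0$ for all $\mu\in\W\lambda$, which completes the induction.

\smallskip
\emph{Step b) Proof of i).} By Step a) and Corollary \ref{sections}, $\D_P^\Sigma$ is a compact generator of the derived category, without higher self-extensions and with $\End(\D_P^\Sigma)^{op}=\A^\Sigma$. Hence $R\Gamma=R\Hom(\D_P^\Sigma,-)$ is an equivalence, \cite{Ke}. It sends $D^{\ge0}$ into $D^{\ge0}$, and $D^{\le0}$ into $D^{\le n}$ for some $n$. Taking orthogonals, its inverse sends $D^{\le0}$ into $D^{\le0}$ and $D^{\ge0}$ into $D^{\ge-n}$. So both functors preserve boundedness.

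\smallskip
\emph{Step c) Proof of ii).} It suffices to show that $R\Gamma(\M)\in D^{\ge0}$ implies $\M\in D^{\ge0}$, for then the equivalence $R\Gamma$ is t-exact. Let $\gamma$ be a dominant $P$-character and choose a chain from $\mu_0=\gamma$ to $\mu_k=w_0\gamma$. The roots
\begin{equation}\label{e:beta}
\beta_i=s_1\cdots s_{i-1}\alpha_i,\qquad1\le i\le k,
\end{equation}
are exactly the positive roots with $(\gamma,\beta_i)>0$. None is in $\Phi_P$. Put $X_0=X$ and let $X_i$ be the $s_i$-partner of $X_{i-1}$. At each stage all $x^{\alpha_i}-q_{\alpha_i}^{2j}$, $j\ge0$, are invertible on $X_{i-1}$. So the partner exists and Lemma \ref{eigen} applies. By Lemma \ref{chain} we get, preserving degrees,
\[h_X(\C_\gamma)\cong h_{X_k}(\C_{w_0\gamma})\hookrightarrow h_{X_k}(\Delta(\gamma))\cong h_X(\Delta(\gamma)).\]
By \eqref{e:hV} and \eqref{e:XM}, $h_\M(\C_\gamma)$ vanishes in negative degrees.

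By Lemma \ref{ample} the objects $\OO\ot\C_\gamma$ generate the category of $\OO$-modules in $\Rep P$. So if $H^i(\M)\ne0$, some $P$-map from some $\C_\gamma$ to the cocycles of degree $i$ is nonzero in cohomology. Then $h^i_\M(\C_\gamma)\neq0$, and $i\ge0$. \qed

\subsection{The conditions are necessary}
Say that $X\in D^b(\CC_B)$ has \emph{twist} $t$ if each $z\in\Z_B$ acts on it by the scalar $z(t)$. If $\alpha(t)\ne1$, the $s_\alpha$-partner of such an $X$ has twist $s_\alpha t$.

\begin{lemma}\label{test}
Let $X$ have twist $t$ and let $\gamma$ be a $P$-character.

i) If $R\Ind_B^GX=0$ and $h_X(\C_\gamma)\ne0$, then $R\Gamma$ kills a nonzero object of $D^b(\Mod(\D_P^t))$.

ii) If $R\Ind_B^GX\in D^{\ge1}$ and $h^0_X(\C_\gamma)\ne0$, then $\Gamma$ is not an equivalence on $\Mod(\D_P^t)$.
\end{lemma}
\begin{proof}
Put $Y=R\pi_*X\in D^b(\CC_P)$. Then $Y\ne0$ in case i), and $Y\notin D^{\ge1}$ in case ii). Form $\bar Y=Y\ot^L_{\Z_P}\C_t$ by means of the bar resolution, so that $\M=\OO\ot\bar Y$ is a complex in $\Mod(\D_P^t)$. The ideal of $t$ in $\Z_P$ is generated by a regular sequence, of length $n=\dim T$, whose members are zero on $Y$. By the Koszul resolution $\bar Y\cong\bigoplus_jY[j]^{\oplus\binom nj}$ in $D(\CC_P)$. By \eqref{e:ind}, $R\Gamma(\M)$ is the same sum of shifts of $R\Ind_B^GX$. This proves i). In case ii), $R\Gamma(\M)$ lies in $D^{\ge1-n}$ and $\M$ does not, so $\Gamma$ is not both exact and faithful.
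\end{proof}

\begin{lemma}\label{base}
Let $\alpha\in\Pi$ and $\alpha(t)=q_\alpha^{2m}$, with $0\le m<\pr\mu\alpha$. There is an $X$ of twist $t$ with $R\Ind_B^GX\in D^{\ge1}$ and $h^0_X(\C_\mu)\ne0$. If $m=0$, then moreover $R\Ind_B^GX=0$, $X$ is $|\mu|$-null, and $h_X(\C_{s_\alpha\mu})\ne0$.
\end{lemma}
\begin{proof}
Put $s=s_\alpha$, $B_s=B\cap L_s$ and $\nu=(m+1)\omega_\alpha$. Let $g\in T$ satisfy $\alpha(g)=1$. Let $\OO(B_s)$ act on $\C_\nu$ by evaluation at $gK_{\nu-2\rho}$. This gives an object of $\CC_{B_s}$: the map $a_E$ is composed of the automorphism $g$ of $E$, the braiding $c^{-1}_{\C_\nu,E}$ and the pairing $e\ot f\mapsto f(K_{-2\rho}e)$. On it $x^\gamma$ acts by $\gamma(g)q^{2(\gamma,\nu-\rho)}$. Since $q^{2(\alpha,\nu-\rho)}=q_\alpha^{2m}$, we can choose $g$ so that the twist is $t$.

Let $X=\Ind_{B_s}^B(\nabla_s(\mu-\nu)\ot\C_\nu)$, made into an object of $\CC_B$ by Frobenius reciprocity as for $\pi_*$. The evaluation map of the induced module commutes with the $x^\gamma$, so $X$ has twist $t$. As $\Ind_{B_s}^B$ is exact,
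\[h_X(E)=\Ext^\bullet_{B_s}(E,\nabla_s(\mu-\nu)\ot\C_\nu),\qquad R\Ind_B^{P_s}X=R\Ind_{L_s}^{P_s}\bigl(\nabla_s(\mu-\nu)\ot R\Ind_{B_s}^{L_s}\C_\nu\bigr).\]
The highest weight vector gives $h^0_X(\C_\mu)\ne0$. The complex $R\Ind_{B_s}^{L_s}\C_\nu$ lies in degree $1$ and vanishes if $m=0$. This gives the claims on $R\Ind_B^GX$.

Let $m=0$ and $|\kappa|<|\mu|$. Then $h_X(\C_\kappa)=\Ext^\bullet_{L_s}(\DD_s\C_{\kappa-\nu},\nabla_s(\mu-\nu))$. This vanishes if $\kappa\notin\mu+\mathbb Z\alpha$. Otherwise all weights of $\DD_s\C_{\kappa-\nu}$ are lower than $\mu-\nu$, and it vanishes as well. Finally $h_X(\Delta_s(\mu))=0$ and $h_X(\C_\mu)\ne0$, which forces $h_X(\C_{s\mu})\ne0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
\emph{Necessity in ii).} Let $\beta>0$, $\beta(t)=1$ and $(\mu,\beta)\ne0$. We show that there is a $|\mu|$-null $X$ of twist $t$ with $R\Ind_B^GX=0$ and $h_X(\C_\mu)\ne0$. For simple $\beta$ this is Lemma \ref{base}, applied to $\mu$ or $s_\beta\mu$. Otherwise choose a simple reflection $s=s_\alpha$ lowering $\beta$. By induction there is such an object for $(s\beta,st,s\mu)$. If $\alpha(t)\ne1$, its $s$-partner does the job, by Lemma \ref{null}. If $\alpha(t)=1$ and $s\mu=\mu$, the object itself does, since $st=t$. If $\alpha(t)=1$ and $s\mu\ne\mu$, use Lemma \ref{base} for $\alpha$.

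When $\beta\notin\Phi_P$ we can take $\mu$ to be a $P$-character, and Lemma \ref{test} i) applies.

\smallskip
\emph{Necessity in iii).} Let $\beta(t)=q_\beta^{2m}$ with $\beta\in\Phi^+\setminus\Phi_P$ and $m\ge0$. Choose a dominant $P$-character $\gamma$ with $\pr\gamma\beta>m$, and a chain from $\gamma$ to $w_0\gamma$, with roots $\beta_i$ as in \eqref{e:beta}. Put $t_i=s_i\cdots s_1t$ and $n_i=\langle\gamma,\beta_i^\vee\rangle$. Then $\alpha_i(t_{i-1})=\beta_i(t)$ and $\langle\mu_{i-1},\alpha_i^\vee\rangle=n_i$.

Since $\beta$ is among the $\beta_i$, there is a least $i$ such that $\beta_i(t)=q_{\beta_i}^{2j}$ for some $0\le j<n_i$. Let $X_{i-1}$ be given by Lemma \ref{base} for $\alpha_i$, $t_{i-1}$ and $\mu_{i-1}$. For $l=i-1,\dots,1$ let $X_{l-1}$ be the $s_l$-partner of $X_l$. By the minimality of $i$ these partners exist, and Lemma \ref{eigen} gives $h_{X_{l-1}}(\C_{\mu_{l-1}})\cong h_{X_l}(\C_{\mu_l})$. So $X_0$ satisfies the hypotheses of Lemma \ref{test} ii).
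\end{proof}

\begin{rem}
In \cite{BK13}, $P$-regularity is phrased using simple roots only. For non-integral weights it has to be read as a condition on all roots. For example, let $G=SL_3$, $P=B$ and $\alpha_1(t)=\alpha_2(t)^{-1}\notin q^{\mathbb Z}$. No simple reflection fixes $t$, yet localization fails by Theorem \ref{main}.
\end{rem}

\section{Appendix}\label{s:app}

\subsection{Comparison with the enveloping algebra}
Let $G$ be semisimple and $q$ generic. Let $\U_q$ be the simply connected quantized enveloping algebra and $\lambda$ a character of its Cartan part. We write all actions on the left, whereas \cite{BK13} lets $P$ act on the right. Let $\Ui$ and $\U_q^{\lo\text{-int}}$ be the parts of $\U_q$ integrable for the adjoint actions of $G$ and $L$, and let $\U_q(\uo)$ be the quantized nilradical of $\mathfrak p$.

The category of \cite[Definition 4.6]{BK13} consists of the $P$-equivariant $\OO\#\U_q^{\lo\text{-int}}$-modules satisfying two conditions. The two actions of $\U_q(\uo)$ agree. The center of $\U_q(\lo)$, acting through the difference of the two actions, has the character attached to $\lambda$.

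\begin{proposition}
This category is equivalent to $\Mod(\D_P^t)$, compatibly with $\Gamma$, where $\gamma(t)=q^{-2(\rho,\gamma)}\lambda(K_{-2\gamma})$ for $\gamma\in\Lambda$.
\end{proposition}
\begin{proof}
\emph{Step a)} We use Majid's transmutation, \cite[7.4]{Maj}. For $X\in\CC_P$ and $V\in\rep G$ put
\[c_{f,v}*m=a_V\bigl(v\ot c_{X,V^*}^{-1}(f\ot m)\bigr).\]
This is a $P$-equivariant action of the reflection equation algebra $(\OO(G)_{ad},*)$, and it determines the maps $a_V$. The standard isomorphism of that algebra onto $\Ui$, see \cite{JL,VY}, is
\begin{equation}\label{e:J}
I(h)=\sum_{\mu\in\Lambda}\sum q^{-2(\rho,\mu)}\,h\bigl(S(\bar\Theta^-)1_\mu\Theta^+\bigr)\;\Theta^-K_{\wt\Theta^+-2\mu}\,\bar\Theta^+,
\end{equation}
where $\bar\Theta=\Theta^{-1}$. So $\CC_P$ is a full subcategory of the category $\mathcal E$ of $P$-equivariant $\Ui$-modules. The action on $V\ot X$ becomes the one given by the coproduct $\Ui\to\U_q\ot\Ui$.

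Let $\U'$ be generated by $\Ui$ and the $K_{2\gamma}$, for $P$-characters $\gamma$. By \cite{JL}, $\U_q(\lo)^{\mathrm{int}}$ is the sum of the $\operatorname{ad}(\U_q(\lo))K_{\gamma-2\mu}$, with $\mu$ dominant and $\gamma$ a $P$-character. Together with the triangular decomposition \cite[6.3, 6.4]{BK13} this gives
\[\U'=\U_q(\bar\uo)\ot(\U'\cap\U_q(\lo))\ot\U_q(\uo),\qquad\U_q^{\lo\text{-int}}=\bigoplus_{\gamma\bmod2}\U'K_\gamma.\]
Let $\CC'_P$ be the category of $P$-equivariant $\U'$-modules on which the two actions of $\U_q(\uo)$ agree. It is also a full subcategory of $\mathcal E$, because $K_{-2\gamma}\in\Ui$ for dominant $\gamma$. On it the $P$-invariants are represented by $M'=\U'/\U'\U_q(\uo)_{>0}$.

\smallskip
\emph{Step b)} Modulo $\U_q\U_q(\uo)_{>0}$ we may replace $\bar\Theta$ in \eqref{e:J} by its analogue for $L$. The components of a quasi-$R$-matrix are dual bases. So $I(h)$ is zero in $M'$ exactly when $h$ vanishes on $\U_q(\mathfrak p)$, and $I$ induces an embedding $M_P(\C)\to M'$ in $\mathcal E$. For a dominant $P$-character $\gamma$, the element $K_{-2\gamma}$ acts on each weight space of $M_P(\C)$ as a nonzero multiple of $e^\gamma$, hence bijectively. So the image is stable under $\U'$, and $M_P(\C)\cong M'$.

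Both subcategories of $\mathcal E$ are closed under sums, kernels, cokernels and $X\mapsto V\ot X\ot\C_\gamma$. By Lemma \ref{ample}, every object of either is the cokernel of a map between sums of objects $V\ot M'\ot\C_\gamma$. Hence $\CC_P=\CC'_P$, and the $\OO$-modules in them agree.

\smallskip
\emph{Step c)} By \eqref{e:z} and \eqref{e:J}, $z_W$ acts on $M'$ as the central element of $\U_q(\lo)$ with Cartan component $\sum_\mu\dim W_\mu\,q^{-2(\rho,\mu)}K_{-2\mu}$. Both central actions commute with $V\ot-$, and for both the functor $-\ot\C_\gamma$ multiplies the $\mu$-th term by $q^{2(\gamma,\mu)}$. So they agree on the above generators, and therefore on all objects. The rest of the center of $\U_q(\lo)$ is generated by the $K_\gamma$. The condition on $K_\gamma$ is that it acts on a vector $m$ by $\lambda(K_\gamma)q^{(\gamma,\wt m)}$. This formula extends the action of $\U'$ on any object of $\Mod(\D_P^t)$ to $\U_q^{\lo\text{-int}}$.
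\end{proof}

For $P=G$ we obtain $\A=(\OO\#\Ui)^G\cong(\Ui)^{op}$, as in \cite[Lemma 4.2]{BK13}. The anti-automorphism fixing the $K_\mu$ and exchanging $E_\alpha$ with $F_\alpha K_\alpha$ preserves $\Ui$ and fixes its center. Hence $\A^t\cong\U_q^\lambda$.

The isomorphism $\A\cong(\OO(G)_{ad},*)^{op}$ is defined over the integral forms, so it holds for every $q$. At a root of unity we take Definition \ref{def} as the definition of the $\D$-module categories. Corollary \ref{tan} needs no comparison of categories, since it uses only Theorem \ref{ind}.

\subsection{Comparison with Tanisaki's formula}
The statement to which \cite{T2} reduces Corollary \ref{tan} is, in the form \cite[(1.2)]{T3},
\[R\Ind(\OO_\zeta(B^-)_{\mathrm{ad}})\cong\OO_\zeta(G)_{\mathrm{ad}}\ot_{\OO(T/\W\bullet)}\OO(T).\]
It is written for the opposite Borel subgroup and for the action $(uh)(y)=h(S^{-1}(u_2)yu_1)$. The Hopf algebra isomorphism $\U_q\cong\U_{q^{-1}}$ fixing the $K_\mu$ exchanges the two Borel subgroups. The algebra automorphism $h\mapsto h(K_{-2\rho}\,\cdot\,)$ carries our adjoint action to his, and the ordinary action of $\W$ to the shifted one. So the statement is Theorem \ref{ind} for $q=\zeta^{-1}$, and Corollary \ref{tan} follows.

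\end{document}
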